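\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage[small]{titlesec}
\usepackage{enumitem,amsmath,amssymb,amsthm,tikz}
\usetikzlibrary{arrows.meta}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tri}{\operatorname{Tri}}

\title{Higher-Order OMv: Counting in Any Dimension\\ Is as Hard as Matrix-Vector Multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent The Online Matrix-Vector Multiplication (OMv) Hypothesis explains the complexity of many dynamic problems. In higher dimensions, however, tight bounds have needed stronger assumptions: the OuMv$_k$ hypotheses of Jin and Xu, in which a stored tensor is contracted with $k$ query vectors. We prove that this hierarchy collapses over the integers and over every fixed finite field. For each $k\ge2$, OuMv$_k$ admits a polynomial speedup if and only if OMv over the same ring does. Consequently, the ordinary Boolean OMv Hypothesis implies that evaluating a degree-$k$ polynomial in $n$ variables takes $n^{k-o(1)}$ time after any polynomial preprocessing. It also implies the $N^{1-1/k-o(1)}$ bound for dynamic skyline counting in dimension $2k-1$. The reduction rests on a nonlinear identity that writes a matrix-vector product in terms of bilinear forms in short vectors, with almost no increase in total size. No such identity holds for all real vectors. Ours holds for $0/1$ vectors, and comes from a majority vote among three copies of the vector.
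\end{abstract}

\section{Introduction}

In the OMv problem, an $n\times n$ Boolean matrix is fixed, and $n$ vectors must be multiplied by it, each before the next is revealed. Henzinger, Krinninger, Nanongkai, and Saranurak~\cite{HKNS15} conjectured that this takes $n^{3-o(1)}$ time, and derived tight lower bounds for many dynamic problems. Alman and Vassilevska Williams~\cite{AV26} recently refuted the 3SUM and APSP Hypotheses. Their algorithm does not apply to OMv, so it matters more than before to know which problems stand or fall with it.

Hu and Polak~\cite{HP24} asked whether tight dynamic lower bounds can be placed on more believable assumptions. They showed that five seemingly harder variants of OMv, obtained by changing the product, are equivalent to it. Their equivalence class leaves out problems that count. It also leaves out the problems whose known tight bounds require an assumption \emph{stronger} than OMv.

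The standard such assumption is due to Jin and Xu~\cite{JX22}. In their OuMv$_k$ problem, we store a subset of $[n]^k$, and a query asks whether it meets a product set $U_1\times\dots\times U_k$. The hypothesis is that a query needs $n^{k-o(1)}$ time. For $k=2$ it is equivalent to the OMv Hypothesis. For larger $k$ it yields tight bounds for geometric problems in high dimensions~\cite{JX22}, and it is used for aggregate queries in databases~\cite{WH26}. Each of these hypotheses implies the previous one, and to our knowledge no converse was known.

There is good reason to doubt a converse. In OuMv$_k$, a query of $kn$ bits meets $N=n^k$ stored entries. The query has only about $N^{1/k}$ bits, compared with $N^{1/2}$ in OMv, and so preprocessing should help more as $k$ grows. For $k$ logarithmic in $N$ it does help, since all answers fit in a table of polynomial size. A reduction from OMv would have to turn an arbitrary query into highly structured ones, while barely increasing the number of stored entries they meet.

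\begin{center}
\emph{Can the lower bounds that rest on higher-order OMv\\ be derived from the OMv Hypothesis itself?}
\end{center}

\subsection{Our contributions}

For problems that count, the answer is yes. Call an online problem \emph{fast} if its naive algorithm can be improved by a polynomial factor. Section~\ref{sec:prelim} has the formal definitions.

\begin{theorem}\label{thm:main}
Let $\A$ be $\Z$ or a fixed finite field, and let $k\ge2$. If any one of the following problems over $\A$ is fast, then all of them are:
\begin{itemize}[nosep]
\item OMv; \hfill $\bigl(\sum_z M[i,z]\,v[z]\bigr)$
\item OMv$_k$; \hfill $\bigl(\sum_{z_1,\dots,z_k} T[i,z_1,\dots,z_k]\,v_1[z_1]\cdots v_k[z_k]\bigr)$
\item OuMv$_k$; \hfill $\bigl(\sum_{z_1,\dots,z_k} T[z_1,\dots,z_k]\,v_1[z_1]\cdots v_k[z_k]\bigr)$
\item Degree-$k$ Evaluation. \hfill $\bigl(p(x_1,\dots,x_n),\ \deg p\le k\bigr)$
\end{itemize}
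For $\A=\Z$ the list also includes \#Equality-OMv and \#Dominance-OMv. All the reductions are deterministic.
\end{theorem}

The first problem does not depend on $k$, so all orders lie in one equivalence class. We have not found even the case $k=2$ in the literature. It says that over a ring, computing the scalar $u^{\mathsf T}Mv$ is as hard as computing the vector $Mv$. The Boolean analogue~\cite{HKNS15} searches for witnesses, a method that does not work for sums.

Boolean OMv reduces to OMv over $\A$. We therefore obtain lower bounds of every order from the standard hypothesis.

\begin{corollary}\label{cor:lower}
Assume the Boolean OMv Hypothesis. For every $k\ge2$ and $\eps>0$, no data structure with polynomial preprocessing time can
\begin{enumerate}[label=(\alph*),nosep]
\item evaluate a stored degree-$k$ polynomial in $n$ variables, over $\Z$ or a fixed finite field, in amortized time $O(n^{k-\eps})$;
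\item count, even modulo $2$, the points of a stored subset of $[n]^k$ inside a query set $U_1\times\dots\times U_k$, in amortized time $O(n^{k-\eps})$;
\item maintain the number of skyline points of a set of at most $N$ points in $\mathbb R^{2k-1}$, in amortized time $O(N^{1-1/k-\eps})$ per update and query.
\end{enumerate}
\end{corollary}

Parts (a) and (b) match brute force. Jin and Xu~\cite{JX22} proved (c) under the OuMv$_k$ Hypothesis, and showed it to be tight for semi-online updates, where the deletion time of a point is known when it is inserted. More generally, by (b), any reduction from OuMv$_k$ that preserves the number of solutions now gives a lower bound under OMv.

Theorem~\ref{thm:main} can also be read as an algorithmic statement. To solve OMv in truly subcubic time, it suffices to evaluate polynomials of some constant degree $k$, however large, in time $O(n^{k-\eps})$.

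\subsection{Technical overview}

Figure~\ref{fig:reductions} shows the reductions. All but one are easy. The exception raises the order from $k$ to $k+1$, and follows from an identity. Let $\eta>0$ be arbitrarily small. We construct a set $J$ of rows and a set $K$ of columns, both of size polynomial in a parameter $s$, such that for all $u\in\Z^J$ and $y\in\{0,1\}^K$,
\begin{equation}\label{eq:identity}
u\otimes y=\sum_{l=1}^{N}\gamma_l(u)\,\Lambda_l\bigl(a_l(y)\otimes b_l(y)\bigr),
\qquad N=O\bigl(|J||K|\,s^{\eta-2}\bigr).
\end{equation}
Here $\gamma_l$ is a linear form, $\Lambda_l$ is a linear map, and $a_l(y)$ and $b_l(y)$ are vectors of length $s$. Pair both sides with a matrix $M$. The product $My$ then becomes a fixed linear function of $N$ bilinear forms of size $s\times s$. Together these forms have only $O(s^\eta)$ times as many coefficients as $M$, and one query vector has become two.

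\begin{figure}[t]
\centering
\begin{tikzpicture}[p/.style={draw,rounded corners,inner sep=.5em,outer sep=.2em},
                    e/.style={thick,-Latex}]
\node[p] (b) at (-5.2,2) {Boolean OMv};
\node[p] (o) at (0,2) {OMv};
\node[p] (u) at (4.8,2) {OuMv$_k$};
\node[p] (v) at (0,0) {OMv$_k$};
\node[p] (d) at (4.8,0) {Degree-$k$ Evaluation};
\draw[e] (o) -- node[above]{\small Obs.~\ref{obs:bool}} (b);
\draw[e] (o) -- node[above]{\small Obs.~\ref{obs:cycle}} (u);
\draw[e] (u) -- node[below,sloped]{\small Obs.~\ref{obs:cycle}} (v);
\draw[e] (v) -- node[left]{\small Theorem~\ref{thm:raise}} (o);
\draw[thick,Latex-Latex] (u) -- node[right]{\small Obs.~\ref{obs:poly}} (d);
\end{tikzpicture}
\caption{Each arrow carries a fast algorithm from its tail to its head.}
\label{fig:reductions}
\end{figure}

\paragraph{Why the identity has to use Boolean entries.}
The identities behind fast matrix multiplication hold for all values of their variables. No identity of that kind can do what we need.

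\begin{observation}\label{obs:barrier}
If the equality in~\eqref{eq:identity} holds for all $y\in\mathbb R^K$, with $a_l$ and $b_l$ differentiable, then $N\ge|J||K|/(2s)$.
\end{observation}

\begin{proof}
Differentiate at a fixed point $y_0$ in direction $h$. The left side becomes $u\otimes h$, and these vectors span $\mathbb R^{J\times K}$. The $l$-th summand stays in the image under $\Lambda_l$ of $\mathbb R^s\otimes b_l(y_0)+a_l(y_0)\otimes\mathbb R^s$, which has dimension at most $2s$.
\end{proof}

\paragraph{Three steps.}
We first consider $u\otimes(f\circ g)$, where $f\circ g$ is the entrywise product of two unrelated vectors. We write it as a sum of \emph{left} pieces, which read $s$ linear forms of $f$ and one entry of $g$, and \emph{right} pieces, which read one linear form of $f$ and $s$ entries of $g$. The total size grows only by a small power of $s$. This step is a constant-size identity followed by a tensor power.

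Next, take three vectors $f_1,f_2,f_3$, each indexed by a cube, and split axis $a$ with $f_a$ in the role of $f$. Suppose that two axes are split to the left and the third is left alone. Then two different vectors are read along two different axes. This is an outer product, as we want. If all three axes are split to the right, every axis is shared by two vectors, and two more splits again produce an outer product. Inclusion--exclusion leaves only three bad terms. In each of them a single axis is split to the left.

Finally, in each bad term two of the three vectors are always read at the same position. We substitute
\[
y=\operatorname{maj}(y,y,y),\qquad\operatorname{maj}(f_1,f_2,f_3)=f_1f_2+f_1f_3+f_2f_3-2f_1f_2f_3 .
\]
When two votes agree, the third is irrelevant. So a bad term stops depending on the one vector that it reads in many places, and becomes cheap.

\subsection{Related work}

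The closest works are~\cite{HP24} and~\cite{JX22}, discussed above. Bringmann, Gr{\o}nlund, K\"unnemann, and Larsen~\cite{BGKL24} derive the OMv Hypothesis from a static assumption about automata. Abboud, Akmal, Safier, and Wallheimer~\cite{AASW26} prove OMv-hardness for matrices of bounded VC-dimension. Henzinger, Lincoln, and Saha~\cite{HLS22} reduce Boolean OMv to average-case OuMv$_2$ over $\mathbb F_2$. Data structures for $u^{\mathsf T}Mv$ over $\mathbb F_2$ are studied in~\cite{CKL18,NR20}. Kedlaya and Umans~\cite{KU11} evaluate preprocessed polynomials very quickly when the degree is large compared with the number of variables. Corollary~\ref{cor:lower}(a) concerns the opposite regime.

Our constant-size identity borrows two known ideas. Multiplying sums and then removing the unwanted products by a cheap correction goes back at least to Sch\"onhage~\cite{Sch81}, whose identity also drives~\cite{AV26}. Grouping row--column pairs so that the interference inside a group involves only a few columns per row is familiar from induced matchings~\cite{BLM93,AMS12} and coded caching~\cite{MN14}. Amplification by tensor powers is standard. We do not use fast matrix multiplication.

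\subsection{Open problems}

Our reduction subtracts, so it needs exact counts. We do not prove that the \emph{Boolean} OuMv$_k$ Hypothesis follows from the OMv Hypothesis. We also do not settle the counting-to-decision question of Hu and Polak, namely whether a fast algorithm for Boolean OMv gives one over $\Z$. Theorem~\ref{thm:main} shows only that this question is the same for all the integer problems listed there. Whether general Min-Plus-OMv reduces to any of them is not answered here either.

The reduction is also far from preserving exponents. One step turns a saving of $\eps$ into a saving of $2^{-O(1/\eps^2)}$. How small can this loss be?

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Let $[n]=\{1,\dots,n\}$, and let $\one$ be the all-ones vector. We identify $\Z^{A\times B}$ with $\Z^A\otimes\Z^B$, and reorder tensor factors freely. The tensor product of two multilinear maps $X$ and $X'$ is the multilinear map determined by
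\[
(X\otimes X')(v_1\otimes v_1',\dots,v_p\otimes v_p')=X(v_1,\dots,v_p)\otimes X'(v_1',\dots,v_p').
\]
The notation $\widetilde O$ hides polylogarithmic factors.

\subsection{Problems}

In each problem below, we receive an object to store and then $n$ queries. A query must be answered before the next one is seen. Entries lie in $\A$, and integers have absolute value $n^{O(1)}$. The parameter $k$ is a constant.

\begin{definition}[OMv$_k$, $k\ge1$]
We store $T\in\A^{[n]^{k+1}}$. A query consists of $v_1,\dots,v_k\in\A^n$. Its answer is the vector whose $i$-th entry is $\sum_{z_1,\dots,z_k}T[i,z_1,\dots,z_k]\,v_1[z_1]\cdots v_k[z_k]$. We write OMv for OMv$_1$.
\end{definition}

\begin{definition}[OuMv$_k$, $k\ge2$]
We store $T\in\A^{[n]^{k}}$. A query consists of $v_1,\dots,v_k\in\A^n$. Its answer is $\sum_{z_1,\dots,z_k}T[z_1,\dots,z_k]\,v_1[z_1]\cdots v_k[z_k]$.
\end{definition}

\begin{definition}[Degree-$k$ Evaluation, $k\ge2$]
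We store the coefficients of a polynomial $p\in\A[x_1,\dots,x_n]$ of total degree at most $k$. A query is a point $x\in\A^n$, and its answer is $p(x)$.
\end{definition}

\begin{definition}[\#Equality-OMv and \#Dominance-OMv]
We store $M\in\Z^{n\times n}$, and a query is a vector $v\in\Z^n$. The answer lists, for each $i$, the number of $z$ with $M[i,z]=v[z]$, respectively with $M[i,z]\le v[z]$.
\end{definition}

\subsection{Hypotheses}

The naive time per query is $n^\kappa$, where $\kappa=k+1$ for OMv$_k$, $\kappa=k$ for OuMv$_k$ and Degree-$k$ Evaluation, and $\kappa=2$ for the last two problems. A problem is \emph{fast} if, for some $\eps>0$, it can be solved in total time $O(n^{\kappa+1-\eps})$, preprocessing included. The Boolean OMv Hypothesis says that OMv over the Boolean semiring is not fast, even for randomized algorithms.

We work on a word RAM with $O(\log n)$-bit words, and use two standard conventions. First, a randomized subroutine is run in $O(\log n)$ independent copies, with a majority vote, so that all of polynomially many calls succeed with high probability. Correct answers are unique, so it does not matter if later queries depend on earlier answers. Second, OMv$_k$ and OuMv$_k$ are linear in each input. By splitting integers into signed bits, an algorithm for $0/1$ entries handles entries of any polynomial magnitude with polylogarithmic overhead. In particular, $\eps$ can be chosen independently of that magnitude.

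\section{Splitting a Boolean vector in two}\label{sec:identity}

This section proves identity~\eqref{eq:identity}. Constants in the $O$-notation may depend on $r$.

\begin{theorem}\label{thm:identity}
Fix an integer $r\ge1$, and let $s=2^{r^2(r+1)\tau}$ for an integer $\tau\ge1$. There are sets $J,K$ of size $s^{O(1)}$ and a number $N\le23\,|J||K|\,s^{20/r-2}$ with the following property. There are linear forms $\gamma_l\colon\Z^J\to\Z$, linear maps $\Lambda_l\colon\Z^{s\times s}\to\Z^{J\times K}$, and polynomial maps $a_l,b_l\colon\Z^K\to\Z^s$ of degree at most two, for $l\in[N]$, such that
\[
u\otimes y=\sum_{l=1}^N\gamma_l(u)\,\Lambda_l\bigl(a_l(y)\otimes b_l(y)\bigr)
\qquad\text{for all }u\in\Z^J,\ y\in\{0,1\}^K .
\]
All coefficients are integers of absolute value $s^{O(1)}$, and can be computed in time $s^{O(1)}$.
\end{theorem}

We first set up some terminology. A multilinear map $P$ is a \emph{piece of shape} $(s_1,\dots,s_p)$ if
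\[
P(u,f_1,\dots,f_p)=\gamma(u)\sum_{i_1\in[s_1]}\cdots\sum_{i_p\in[s_p]}
\varphi_{1,i_1}(f_1)\cdots\varphi_{p,i_p}(f_p)\,\lambda_{i_1,\dots,i_p}
\]
for some linear forms $\gamma,\varphi_{a,i}$ and fixed vectors $\lambda_{i_1,\dots,i_p}$. Its \emph{size} is $s_1\cdots s_p$. For $p=2$, the piece is \emph{plain} if every form applied to its last argument just reads one coordinate. We will use two rules, both of which preserve plainness.
\begin{itemize}[nosep]
\item The tensor product of two pieces is a piece, and their shapes multiply entrywise.
\item If $s_a'$ divides $s_a$ for every $a$, then a piece of shape $(s_1,\dots,s_p)$ can be \emph{cut} into a sum of pieces of shape $(s_1',\dots,s_p')$ with the same total size.
\end{itemize}

For finite sets $J,K$, define
\[
\Delta_{J,K}(u,f,g)=u\otimes(f\circ g),\qquad u\in\Z^J,\quad f,g\in\Z^K .
\]
This map is a sum of $|J||K|$ plain pieces of shape $(1,1)$. Also, $\Delta_{J,K}\otimes\Delta_{J',K'}=\Delta_{J\times J',K\times K'}$.

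\begin{lemma}\label{lem:base}
Let $d\ge2$ divide $q$. Let $K=[q]$, and let $J$ be the set of the $dq^{d-1}$ axis-parallel lines of the grid $[q]^d$. Then $\Delta_{J,K}=L+R$, where
\begin{itemize}[nosep]
\item $L$ is a sum of plain pieces of shape $(q,1)$ and total size at most $d\,|J||K|$;
\item $R$ is a sum of plain pieces of shape $(1,d)$ and total size $2\,|J||K|$.
\end{itemize}
\end{lemma}

\begin{proof}
For $x\in[q]^d$ and $i\in[d]$, let $\ell(x,i)$ be the line through $x$ in direction $i$. The map $(x,i)\mapsto(\ell(x,i),x_i)$ is a bijection onto $J\times K$. Let $e_{x,i}\in\Z^{J\times K}$ be the corresponding unit vector. Then
\[
\Delta_{J,K}(u,f,g)=\sum_{x}\sum_{i}u(\ell(x,i))\,f(x_i)\,g(x_i)\,e_{x,i}.
\]
For a point $x$ and a line $\ell=\ell(x,i)$, put
\[
\bar u(x)=\sum_i u(\ell(x,i)),\quad
\bar f(x)=\sum_h f(x_h),\quad
\bar f(\ell)=\sum_{h\ne i}f(x_h),\quad
G_x=\sum_h g(x_h)\,e_{x,h}.
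\]
The value $\bar f(\ell)$ does not depend on the choice of $x\in\ell$. Define
\[
R(u,f,g)=\sum_x\bar u(x)\,\bar f(x)\,G_x-\sum_{\ell}u(\ell)\,\bar f(\ell)\sum_{x\in\ell}G_x .
\]
The first sum consists of $q^d$ plain pieces of shape $(1,d)$. The second consists of $|J|$ plain pieces of shape $(1,q)$, since $\sum_{x\in\ell}G_x$ is linear in $g\in\Z^q$. We cut the latter into shape $(1,d)$. Each of the two sums has total size $dq^d=|J||K|$.

Since $\bar f(x)-\bar f(\ell(x,i))=f(x_i)$, we have
\[
R(u,f,g)=\sum_x\sum_{i}\sum_{h}u(\ell(x,i))\,f(x_i)\,g(x_h)\,e_{x,h}.
\]
The terms with $h=i$ add up to $\Delta_{J,K}$. Let $L$ be minus the sum of the other terms, and group them by the pair $(\ell,h)$, where $\ell=\ell(x,i)$. As $h\ne i$, the coordinate $x_h$ has a constant value $\ell_h$ on $\ell$. So the group is
\[
-\,u(\ell)\,g(\ell_h)\sum_{x\in\ell}f(x_i)\,e_{x,h},
\]
a plain piece of shape $(q,1)$. There are $(d-1)|J|$ groups.
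\end{proof}

In Lemma~\ref{lem:base}, the overhead $d$ of $L$ equals the width of the pieces of $R$. A tensor power with a stopping rule makes the overhead small compared with both widths.

\begin{lemma}\label{lem:split}
Let $r,t\ge1$ be integers and $s=2^{r^2t}$. There are sets $J,K$ with $|K|=s^{r+1}$ and $|J|\le|K|^{2^r}$ such that $\Delta_{J,K}=L+R$, where $L$ is a sum of plain pieces of shape $(s,1)$ and $R$ is a sum of plain pieces of shape $(1,s)$. The number of pieces in $L$ and $R$ together is at most $|J||K|\,s^{4/r-1}$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:base} with $d=2^r$ and $q=d^r$, and write its conclusion as $\Delta_*=L_*+R_*$. Let $m=(r+1)t$, and let $J$ and $K$ be the $m$-th Cartesian powers of the two index sets. Then $|K|=q^m=s^{r+1}$, $|J|\le q^{dm}=|K|^{2^r}$, and $\Delta_{J,K}=\Delta_*^{\otimes m}$.

Expand $\Delta_*^{\otimes m}$ from left to right, replacing one factor $\Delta_*$ at a time by $L_*+R_*$. Stop expanding a summand as soon as it contains $t$ factors $L_*$ or $rt$ factors $R_*$. This happens within $m$ steps, so there are at most $2^m\le2^{2rt}$ summands in the end.

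Consider a summand with $a\le t$ factors $L_*$ and $b\le rt$ factors $R_*$. Write its remaining factors $\Delta_*$ as sums of pieces of shape $(1,1)$. The summand is then a sum of plain pieces of shape $(q^a,d^b)$, whose total size is at most
\[
d^a\,2^b\,|J||K|\le2^{2rt}\,|J||K|.
\]
If $a=t$, then $q^a=s$. We cut the pieces into shape $(s,1)$ and put them in $L$. Otherwise $b=rt$ and $d^b=s$. We cut the pieces into shape $(1,s)$ and put them in $R$. The total size is at most $2^{4rt}|J||K|=s^{4/r}|J||K|$, and every piece has size $s$.
\end{proof}

From now on, $r,\tau,s$ are as in Theorem~\ref{thm:identity}. Put $S=s^{r+1}$ and $\rho=s^{4/r}$. We use Lemma~\ref{lem:split} at two scales.
\begin{itemize}
\item The \emph{small split} has parameters $(r,(r+1)\tau)$ and index sets $J_0,K_0$. Here $|K_0|=S$, and there are at most $|J_0|\,S\rho/s$ pieces, of shape $(s,1)$ or $(1,s)$.
\item The \emph{large split} has parameters $(r(r+1),\tau)$ and index sets $J_1,K_1$. Its pieces have shape $(S,1)$ or $(1,S)$, because $2^{r^2(r+1)^2\tau}=S$. There are at most $|J_1||K_1|\rho/S$ of them, because $S^{4/(r(r+1))}=\rho$.
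\end{itemize}
Call a piece \emph{good} if its shape is a permutation of $(s,s,1)$. For three matrices $F_1,F_2,F_3\in\Z^{S\times S}$, define $\Tri(F_1,F_2,F_3)\in\Z^{S\times S\times S}$ by
\[
\Tri(F_1,F_2,F_3)[\alpha,\beta,\delta]=F_1[\beta,\delta]\,F_2[\alpha,\delta]\,F_3[\alpha,\beta].
\]

\begin{lemma}\label{lem:tri}
The map $(v,F_1,F_2,F_3)\mapsto v\otimes\Tri(F_1,F_2,F_3)$, where $v\in\Z^{J_0\times J_0}$, is a sum of at most $|J_0|^2S^3\rho^2/s^2$ good pieces.
\end{lemma}

\begin{proof}
Identify $[S]$ with $K_0$. By multilinearity, it suffices to give a decomposition that is valid on inputs of the form
\[
v=v'\otimes v'',\qquad F_1=p_1\otimes q_1,\qquad F_2=o_2\otimes q_2,\qquad F_3=o_3\otimes p_3 .
\]
On these inputs the map equals
\[
\bigl(v'\otimes(o_2\circ o_3)\bigr)\otimes v''\otimes(p_1\circ p_3)\otimes(q_1\circ q_2).
\]
Apply the small split to the first factor. Each resulting piece reads $s$ forms of one of $o_2,o_3$ and a single form of the other. We continue according to which.
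\begin{itemize}[nosep]
\item If it reads $s$ forms of $o_2$, apply the small split to $v''\otimes(p_1\circ p_3)$, and expand $q_1\circ q_2$ into its $S$ coordinates.
\item If it reads $s$ forms of $o_3$, apply the small split to $v''\otimes(q_1\circ q_2)$, and expand $p_1\circ p_3$ into its $S$ coordinates.
\end{itemize}
In both cases, the second split involves only the two matrices that were \emph{not} read $s$ times by the first. A product of linear forms on the two factors of $F_a$ is a linear form on $F_a$, and likewise for $v$. So every final summand reads one form of $v$, reads $s$ forms from each of two different matrices, and reads one form of the third. It is therefore a good piece. There are at most $(|J_0|S\rho/s)^2\cdot S$ summands.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:identity}]
Let $K=K_1^3$, $J=J_1^3\times J_0^2$, and $V=(|J_1||K_1|)^3$, so that $|J||K|=V|J_0|^2$. Call an expression $\gamma(u)\Lambda(a(y)\otimes b(y))$, of the form in the theorem, a \emph{term}. Substituting $y$ or $\one$ for each of $f_1,f_2,f_3$ in a good piece gives a term: $a$ and $b$ list the two families of $s$ forms, and the single remaining form is multiplied into $b$.

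\paragraph{Inclusion--exclusion.}
Write the large split as $\Delta_{J_1,K_1}=L+R$. For $u\in\Z^{J_1}$, $f_1,f_2,f_3\in\Z^{K_1}$, and $\{a,b,c\}=\{1,2,3\}$, define the following maps of $(u,f_1,f_2,f_3)$:
\[
D=u\otimes(f_1\circ f_2\circ f_3),\qquad
L_a=L(u,f_a,f_b\circ f_c),\qquad
R_a=R(u,f_a,f_b\circ f_c).
\]
Thus $R_a=D-L_a$. For $I\subseteq\{1,2,3\}$, let $X_I$ be the threefold tensor product whose $a$-th factor is $L_a$ if $a\in I$, and $D$ otherwise. Let $X_*=R_1\otimes R_2\otimes R_3$. All these maps take arguments in $\Z^{J_1^3}\times(\Z^K)^3$. Expanding $X_*$ gives
\begin{equation}\label{eq:ie}
X_\emptyset=X_*-\sum_{I\ne\emptyset}(-1)^{|I|}X_I .
\end{equation}
For any such map $X$ and any $y\in\{0,1\}^K$, put
\[
X[u',y]=X(u',y,y,\one)+X(u',y,\one,y)+X(u',\one,y,y)-2X(u',y,y,y).
\]
We have $X_\emptyset(u',f_1,f_2,f_3)=u'\otimes(f_1\circ f_2\circ f_3)$ and $y\circ y=y$. Hence $X_\emptyset[u',y]=u'\otimes y$.

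The desired identity is linear in $u$, so it suffices to prove it for $u=u'\otimes v$, where $u'\in\Z^{J_1^3}$ and $v\in\Z^{J_0^2}$. For such $u$ we have $u\otimes y=v\otimes X_\emptyset[u',y]$. By~\eqref{eq:ie}, it remains to express $v\otimes X[u',y]$ as a sum of few terms, for $X=X_*$ and for each $X=X_I$ with $I\ne\emptyset$.

\paragraph{One left factor.}
Let $I=\{1\}$. The other two singletons are symmetric. In every factor of $X_I$, the vectors $f_2$ and $f_3$ appear only through their entrywise product. Therefore
\[
X_I(u',f_1,f_2,f_3)=Y(u',f_1,f_2\circ f_3),\qquad\text{where }Y=L\otimes\Delta_{J_1,K_1}\otimes\Delta_{J_1,K_1}.
\]
Indeed, both sides are multilinear, and they agree on rank-one arguments. Using $y\circ y=y$ again,
\[
X_I[u',y]=Y(u',y,y)+Y(u',y,y)+Y(u',\one,y)-2Y(u',y,y)=Y(u',\one,y).
\]
The map $Y$ is a sum of at most $V\rho/S$ plain pieces of shape $(S,1)$. When its middle argument is fixed to $\one$, each piece becomes $\gamma(u')\,y(z)\,\lambda$, for a fixed coordinate $z$ and a fixed vector $\lambda$. This is a term, after padding with zeros. Expanding $v$ into its $|J_0|^2$ coordinates and using $S\ge s^2$, we get at most $|J||K|\rho/s^2$ terms.

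\paragraph{Two or three left factors.}
Let $|I|\ge2$. The pieces of $L$ are plain, and $(f_b\circ f_c)(z)=f_b(z)f_c(z)$. So $L_a$ is a sum of pieces whose shape has $S$ in position $a$ and $1$ elsewhere, with total size at most $|J_1||K_1|\rho$. The map $D$ is a sum of $|J_1||K_1|$ pieces of shape $(1,1,1)$. Hence $X_I$ is a sum of pieces whose shape has $S$ in at least two positions, with total size at most $V\rho^3$. Since $s$ divides $S$, we can cut them into at most $V\rho^3/s^2$ good pieces. The four substitutions and the expansion of $v$ give at most $4|J||K|\rho^3/s^2$ terms.

\paragraph{Three right factors.}
The pieces of $R$ are plain as well. So $R_a$ is a sum of at most $|J_1||K_1|\rho/S$ maps of the form
\[
\gamma(u)\,\varphi(f_a)\sum_{i\in[S]}f_b(z_i)\,f_c(z_i)\,\lambda_i .
\]
Choose one such map for each $a=1,2,3$, and call their summation indices $\alpha,\beta,\delta$, respectively. In the tensor product of the three maps, the linear form applied to $f_1$ depends only on $(\beta,\delta)$. The one applied to $f_2$ depends only on $(\alpha,\delta)$, and the one applied to $f_3$ depends only on $(\alpha,\beta)$. The product therefore equals
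\[
\gamma'(u')\,\Lambda'\bigl(\Tri(F_1,F_2,F_3)\bigr),
\]
where $\gamma'$ and $\Lambda'$ are linear, and $F_a$ is a linear function of $f_a$. There are at most $V\rho^3/S^3$ such products. Tensor each one with $v$ and apply Lemma~\ref{lem:tri}. This writes $v\otimes X_*$ as a sum of at most
\[
\frac{V\rho^3}{S^3}\cdot\frac{|J_0|^2S^3\rho^2}{s^2}=\frac{|J||K|\rho^5}{s^2}
\]
good pieces. The four substitutions give at most $4|J||K|\rho^5/s^2$ terms.

\paragraph{Total.}
There are three sets $I$ of size one and four of size at least two. So the number of terms is at most
\[
(3\rho+16\rho^3+4\rho^5)\,\frac{|J||K|}{s^2}\le23\,|J||K|\,s^{20/r-2}.
\]
Finally, the pieces in Lemma~\ref{lem:split} are explicit tensor products of $O(\log s)$ objects of constant size. The rest of the construction applies a constant number of tensor products and compositions in dimension $s^{O(1)}$. This gives the stated bounds on the coefficients and on the construction time.
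\end{proof}

\section{Reduction from \texorpdfstring{OMv$_k$ to OMv$_{k+1}$}{OMv(k) to OMv(k+1)}}\label{sec:raise}

We now apply the identity to blocks of the first query vector. The blocks are short, so most of the running time is spent in the assumed algorithm.

\begin{theorem}\label{thm:raise}
Let $k\ge1$. If OMv$_{k+1}$ over $\A$ is fast, then so is OMv$_k$ over $\A$.
\end{theorem}

\begin{proof}
Suppose that an instance of OMv$_{k+1}$ of side $s$, with $s$ queries, can be solved in time $\widetilde O(s^{k+3-\eps})$, where $0<\eps\le1$. By restarting after every $s$ queries, we can answer any sequence of at least $s$ queries in amortized time $\widetilde O(s^{k+2-\eps})$.

Let $r=\lceil40/\eps\rceil$. Choose a constant $C$ such that, in Theorem~\ref{thm:identity}, $s^C$ bounds $|J||K|s$, the number $N$, the construction time, and the time to evaluate all $a_l$ and $b_l$ on one vector. Take the largest admissible $s$ with $s^{2C}\le n$. The admissible values form a geometric progression, so $s=\Theta(n^{1/(2C)})$.

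We may assume that $v_1\in\{0,1\}^n$ in every query. Over $\Z$, split $v_1$ into $O(\log n)$ signed bit vectors. Over a finite field, write $v_1$ as a combination of the indicator vectors of its values. The identity has integer coefficients, so it holds in $\A$.

Pad the stored tensor $T$ with zeros, so that the range of the output index is divisible by $|J|s$, that of $z_1$ by $|K|$, and those of $z_2,\dots,z_k$ by $s$. Each range at most doubles. Write the output index as $(p,j)$, with $j\in J$. Write $z_1$ as $(c,z)$, with $z\in K$. Let $y_c\in\{0,1\}^K$ be the $c$-th block of $v_1$, and abbreviate $\bar z=(z_2,\dots,z_k)$.

\paragraph{Preprocessing.}
For fixed $p,c,\bar z$, let $M_{p,c,\bar z}\in\A^{J\times K}$ be the matrix with entries $T[(p,j),(c,z),\bar z]$. For each $l\in[N]$ and each $c$, compute the tensor
\[
T_{l,c}[p,i,i',\bar z]=\bigl\langle M_{p,c,\bar z},\,\Lambda_l(e_i\otimes e_{i'})\bigr\rangle,\qquad i,i'\in[s],
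\]
where $e_i$ is the $i$-th unit vector and $\langle\cdot,\cdot\rangle$ is the entrywise inner product. These tensors have $k+2$ indices. Their total number of entries is
\[
O\Bigl(N\cdot\frac n{|K|}\cdot\frac n{|J|}\cdot s^2\cdot n^{k-1}\Bigr)=O\bigl(n^{k+1}s^{\eps/2}\bigr).
\]
One entry takes $O(s^C)=O(\sqrt n)$ time, so all of them take $O(n^{k+7/4})$ time. Over $\Z$, the entries have absolute value $n^{O(1)}=s^{O(1)}$. Cut the tensors into cubes of side $s$, and give each cube to its own copy of the OMv$_{k+1}$ algorithm, with $p$ as the output index.

\paragraph{Queries.}
Compute $a_l(y_c)$ and $b_l(y_c)$ for all $l$ and $c$, in time $O(ns^C)=O(n^{3/2})$. Query each cube of $T_{l,c}$ with these two vectors and the appropriate blocks of $v_2,\dots,v_k$. Adding up the answers gives, for all $l$ and $p$,
\[
W_l[p]=\sum_c\sum_{i,i',\bar z}T_{l,c}[p,i,i',\bar z]\;a_l(y_c)[i]\;b_l(y_c)[i']\;v_2[z_2]\cdots v_k[z_k].
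\]
Output $\sum_l\gamma_l(e_j)\,W_l[p]$ at position $(p,j)$. This last step takes $O(nN)=O(n^{3/2})$ time.

For correctness, apply Theorem~\ref{thm:identity} with $u=e_j$ and $y=y_c$, and take the inner product with $M_{p,c,\bar z}$:
\[
\sum_{z\in K}T[(p,j),(c,z),\bar z]\,y_c[z]
=\sum_l\gamma_l(e_j)\sum_{i,i'}T_{l,c}[p,i,i',\bar z]\;a_l(y_c)[i]\;b_l(y_c)[i'].
\]
Multiply by $v_2[z_2]\cdots v_k[z_k]$ and sum over $c$ and $\bar z$. The left side becomes the required output, and the right side becomes ours.

\paragraph{Running time.}
There are $O(n^{k+1}s^{\eps/2}/s^{k+2})$ cubes. Each costs $\widetilde O(s^{k+2-\eps})$ amortized time per query, which also covers passing its inputs and adding its outputs. The total time for $n$ queries is
\[
\widetilde O\bigl(n^{k+2}s^{-\eps/2}+n^{k+7/4}\bigr).
\]
Since $s=n^{\Omega(1)}$, the problem is fast.
\end{proof}

\section{Remaining reductions}\label{sec:remaining}

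The reductions in this section are routine or known. We include them to complete the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:lower}.

\subsection{Closing the cycle}

\begin{observation}\label{obs:cycle}
Let $k\ge2$. If OMv is fast, then so is OuMv$_k$. If OuMv$_k$ is fast, then so is OMv$_k$.
\end{observation}

\begin{proof}
For the first claim, view $T$ as $n^{k-2}$ matrices indexed by its last two coordinates. Multiply each by $v_k$ using the OMv algorithm, and finish the query in $O(n^{k-1})$ further time. For the second claim, use one OuMv$_k$ instance per output index.
\end{proof}

\begin{observation}\label{obs:poly}
OuMv$_k$ is fast if and only if Degree-$k$ Evaluation is fast.
\end{observation}

\begin{proof}
A $k$-linear form is a polynomial of degree $k$ in $kn$ variables. Conversely, homogenize $p$ with a new variable $x_0$, and store the coefficient of each monomial in one corresponding entry of a tensor. Then $p(x)$ is the answer to the query in which all $k$ vectors equal $(1,x_1,\dots,x_n)$.
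\end{proof}

The next proof uses the arguments of Hu and Polak~\cite{HP24} for the decision versions, which turn out to preserve counts.

\begin{observation}\label{obs:count}
OMv over $\Z$, \#Equality-OMv, and \#Dominance-OMv are either all fast or all not fast.
\end{observation}

\begin{proof}
Suppose that OMv over $\Z$ takes time $O(n^{3-\eps})$, and let $t=\lceil n^{\eps/2}\rceil$. For each $h\in[t]$, one product of $0/1$ indicators counts the matches with the $h$-th most frequent value of each column. Any other value occurs at most $n/t$ times in its column, so its matches can be listed directly. This solves \#Equality-OMv in time $\widetilde O(tn^{3-\eps}+n^3/t)$.

For \#Dominance-OMv, replace each matrix or query entry by the number of distinct values of $M$ that do not exceed it. This preserves every comparison $M[i,z]\le v[z]$, and makes the entries nonnegative and at most $n^2$. Now $a\le b$ holds exactly when $a$ and $b+1$ differ, with $a$ having a zero in the highest bit position where they differ. That position is unique. For each position, the condition is an equality test on the higher bits, with non-matching dummy values wherever the current bit is wrong. The sum of these $O(\log n)$ equality counts is the dominance count.

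Finally, for $M[i,z],v[z]\in\{0,1\}$, we have $M[i,z]v[z]=1$ exactly when $2-M[i,z]\le v[z]$. So \#Dominance-OMv computes integer products of $0/1$ inputs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If OMv$_k$ is fast, then $k-1$ applications of Theorem~\ref{thm:raise} show that OMv is fast. Observations~\ref{obs:cycle}, \ref{obs:poly}, and~\ref{obs:count} give the other implications.
\end{proof}

\subsection{Reduction from Boolean OMv, and polynomial preprocessing}

\begin{observation}\label{obs:bool}
If OMv over $\A$ is fast, then Boolean OMv has a fast randomized algorithm.
\end{observation}

\begin{proof}
Over $\Z$, test which outputs are positive. Over a finite field, replace each $1$ of the matrix by an independent uniformly random element. An output with no witness is then zero, and an output with a witness is uniform. So $O(\log n)$ independent copies give all answers with high probability.
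\end{proof}

\begin{observation}[cf.~\cite{HKNS15,JX22}]\label{obs:pre}
Suppose that, for some constants $c$ and $\eps>0$, any polynomial number $Q$ of OuMv$_k$ queries can be answered in total time $O(n^c+Qn^{k-\eps})$. Then OuMv$_k$ is fast.
\end{observation}

\begin{proof}
Assume that $c\ge k$ and $\eps\le1$. Cut the tensor into cubes of side $b=\lceil n^{1/c}\rceil$, and run the algorithm on each cube. Then $n$ queries take time $\widetilde O\bigl((n/b)^k(b^c+nb^{k-\eps})\bigr)=\widetilde O(n^{k+1}/b^\eps)$.
\end{proof}

\subsection{Reduction to dynamic skyline counting}

A point is on the \emph{skyline} of a set if no other point of the set is at least as large in every coordinate. The construction in part (c) below follows Jin and Xu~\cite{JX22}. We give it to show that it recovers the exact count.

\begin{proof}[Proof of Corollary~\ref{cor:lower}]
We show that each of the three data structures solves OuMv$_k$, over $\Z$ or a finite field, within the bound of Observation~\ref{obs:pre}. Theorem~\ref{thm:main} and Observation~\ref{obs:bool} then contradict the hypothesis. For (a), use that a $k$-linear form is a polynomial of degree $k$. For (b), counting modulo $2$ is OuMv$_k$ over $\mathbb F_2$.

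For (c), let $T\subseteq[n]^k$. Group the first $2k-2$ coordinates of $\mathbb R^{2k-1}$ into $k-1$ pairs. For each $z\in T$, store the point $p(z)$ whose $a$-th pair is $\bigl((n+1)z_a-z_k,\,-z_a\bigr)$ and whose last coordinate is $z_k$. These points are pairwise incomparable. Indeed, $p(z)\le p(z')$ gives $z_k\le z_k'$ and
\[
0\le(n+1)(z_a-z_a')\le z_k-z_k'\le0\qquad\text{for all }a<k,
\]
so $z=z'$.

Let $\Omega=(n+1)^2$. Given a query $U_1\times\dots\times U_k$, insert one point for each $a<k$ and each $c\in[n]\setminus U_a$. Its $a$-th pair is $((n+1)c,-c)$, and all its other coordinates are $\Omega$. It dominates $p(z)$ exactly when $z_a=c$. Then, for $\theta=0,\dots,n$ in turn, insert $(\Omega,\dots,\Omega,\theta)$, ask for the size of the skyline, and delete this point.

At each of these moments, all the inserted points are on the skyline. Subtracting their number leaves
\[
\#\{z\in T: z_a\in U_a\text{ for all }a<k,\text{ and }z_k>\theta\}.
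\]
Consecutive differences give the count for each value of $z_k$, and we add these counts over $U_k$. Afterwards we delete the remaining inserted points. One query uses $O(n)$ operations on a set of $N=O(n^k)$ points, and all deletion times are known at insertion. Its amortized cost is thus $O(n\cdot N^{1-1/k-\eps})=O(n^{k-k\eps})$, where we may assume that $\eps\le1-1/k$. This solves OuMv$_k$ over $\Z$ for $0/1$ inputs, which suffices.
\end{proof}

\end{document}
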